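\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ty}{\tilde{y}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\trdeg}{tr.deg}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\numberwithin{equation}{subsubsection}

\begin{document}

\title[Periods and Carlitz logarithms for varying $\theta$]{Periods of
polylogarithmic $t$-motives and algebraic independence of Carlitz logarithms for varying $\theta$}
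\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Papanikolas proved that the periods of a $t$-motive over $\overline{\FF_q(\theta)}$ have transcendence degree equal to the dimension of its Galois group. For the $t$-motives of Carlitz logarithms and polylogarithms, we prove the optimal lower bound when the coefficients are arbitrary and, at the same time, $\theta$ runs through several pairwise algebraically independent values. As a consequence, the Carlitz exponential satisfies Schanuel's inequality as a function of the two variables $\theta$ and $z$. No Diophantine condition is imposed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Periods of $t$-motives}

\subsubsection{Notation}
Let $q$ be a power of a prime $p$, and let $\KK$ be the completed algebraic closure of a field of Laurent series over $\FF_q$. For $g=\sum g_it^i$ we write $g^{(s)}=\sum g_i^{q^s}t^i$. Transcendence degrees are taken over $\FF_q$ unless another field is indicated.

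\subsubsection{The period theorem}
Fix $\theta\in\KK$ with $|\theta|>1$. Let $M$ be a $t$-motive over $\overline{\FF_q(\theta)}$, given by a polynomial matrix $\Phi$ with $\det\Phi=c(t-\theta)^s$, and let $\Psi$ be an entire rigid analytic trivialization of $\Phi$. The main theorem of Papanikolas \cite[Thm.~1.1.7]{P} can be written
\begin{equation}\label{E:Pap}
\trdeg \FF_q(\theta,\Psi(\theta))=1+\dim\Gamma_M,
\end{equation}
where $\Gamma_M$ is the Galois group of $M$.

Every $\theta$ with $|\theta|>1$ gives a copy of this theory inside $\KK$. Formula \eqref{E:Pap} concerns one copy at a time, and it requires the coefficients of $M$ to be algebraic over $\FF_q(\theta)$. We remove both restrictions together for the following $t$-motives, which account for the periods studied in \cite[\S6]{P} and \cite{CY}.

\subsubsection{Polylogarithmic $t$-motives}
Choose $\zeta$ with $\zeta^{q-1}=-\theta$, and put
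\[
\tpi_\theta=\theta\zeta\prod_{k\ge1}\bigl(1-\theta^{1-q^k}\bigr)^{-1},\qquad
\Li_{\theta,n}(\alpha)=\sum_{k\ge0}\frac{\alpha^{q^k}}{(\theta-\theta^q)^n\cdots(\theta-\theta^{q^k})^n}.
\]
Here $n\ge1$, and $\alpha$ is any element of $\KK$ with $|\alpha|<|\theta|^{nq/(q-1)}$. Since $\Li_{\theta,pn}(\alpha^p)=\Li_{\theta,n}(\alpha)^p$, we assume $p\nmid n$. A \emph{polylogarithmic $t$-motive for $\theta$} is a direct sum $M$ of the Carlitz motive and finitely many motives with matrices
\[
\begin{bmatrix}(t-\theta)^n&0\\ \alpha^{1/q}(t-\theta)^n&1\end{bmatrix}.
\]
Let $L_M$ be the field generated over $\FF_q$ by $\theta$, $\tpi_\theta$, and the numbers $\alpha$ and $\Li_{\theta,n}(\alpha)$ that occur. Let $\Gamma_M$ be the difference Galois group of $M$ over $\KK(t)$. By \cite[Thm.~4.2.11]{P}, its dimension is $\trdeg_{\KK(t)}\KK(t)(\Psi)$, where $\Psi$ is a rigid analytic trivialization. This is the only property of $\Gamma_M$ that we use.

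Our main result, proved in \S\ref{SS:End}, is the following.

\begin{theorem}\label{T:Main}
Let $\theta_1,\dots,\theta_m\in\KK$ have absolute value greater than $1$ and be pairwise algebraically independent over $\FF_q$. Let $M_i$ be a polylogarithmic $t$-motive for $\theta_i$. Then
\[
\trdeg\,(L_{M_1}\cdots L_{M_m})\ \ge\ 1+\sum_{i=1}^m\dim\Gamma_{M_i}.
\]
\end{theorem}

\subsection{Algebraic independence of Carlitz logarithms}

\subsubsection{The Carlitz exponential in two variables}
For $|\theta|>1$ and $z\in\KK$, put
\[
\exp_\theta(z)=\sum_{k\ge0}z^{q^k}\prod_{j=0}^{k-1}\bigl(\theta^{q^k}-\theta^{q^j}\bigr)^{-1}.
\]
Its kernel is $\FF_q[\theta]\tpi_\theta$, and its local inverse is $\Li_{\theta,1}$. In \S\ref{S:App} we deduce the next two statements.

\begin{theorem}\label{T:Schanuel}
Let $\theta_1,\dots,\theta_m$ be as in Theorem~\ref{T:Main}. For each $i$, let $\lambda_{i1},\dots,\lambda_{ir_i}\in\KK$ be linearly independent over $\FF_q(\theta_i)$. Then
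\[
\trdeg\FF_q\bigl(\theta_i,\ \lambda_{ij},\ \exp_{\theta_i}(\lambda_{ij}) : i,j\bigr)\ \ge\ 1+r_1+\dots+r_m.
\]
\end{theorem}

\begin{corollary}\label{C:Tower}
Let $\theta_1,\theta_2,\ldots\in\KK$ have absolute value greater than $1$. Suppose that for each $i$ there is a $\lambda_i\ne0$ such that one of $\lambda_i$, $\exp_{\theta_i}(\lambda_i)$ equals $\theta_{i+1}$ and the other is algebraic over $\FF_q(\theta_1,\dots,\theta_i)$. Then $\theta_1,\theta_2,\dots$ are algebraically independent over $\FF_q$.
\end{corollary}

The choice $\theta_{i+1}=\lambda_i=\tpi_{\theta_i}$ gives equality in both theorems, for every $m$. Some hypothesis on the $\theta_i$ is necessary, because $\exp_{\theta+1}=\exp_\theta$.

\subsubsection{Earlier work}
For $m=1$ and algebraic coefficients, Theorem~\ref{T:Main} is contained in \eqref{E:Pap}, whose proof rests on the criterion of Anderson, Brownawell and Papanikolas \cite{ABP}. The Galois groups in that case were determined in \cite{P} and by Chang and Yu \cite{CY}. Chang \cite{Chang} extended \eqref{E:Pap} to other algebraic values of $t$.

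For $m=1$, Theorem~\ref{T:Schanuel} is the analogue of Schanuel's conjecture considered by Denis \cite{D95}; see also \cite{Pe}. It contains the theorem of Papanikolas on logarithms \cite[Thm.~1.2.6]{P} and the Carlitz case of Thiery's Lindemann--Weierstrass theorem \cite{Th}. A functional analogue appears in \cite{AS}. Recent results on periods of several modules and their hyperderivatives \cite{MN} concern a single $\theta$ and algebraic coefficients. The object of this paper is the case of arbitrary $m$. The proof does not assume the case $m=1$.

\subsubsection{Scope}
It is natural to expect Theorem~\ref{T:Main} for all rigid analytically trivial $t$-motives over $\KK$. We do not prove this. The shape of our motives is used in an essential way in Proposition~\ref{P:Jets} and Lemma~\ref{L:Small}.

\subsection{Methods of proof}

\subsubsection{Twisting and differentiating}
Following Denis \cite{D06} (see also \cite{E}), we regard periods as values of solutions of Mahler equations. A sufficiently high twist of a nonzero polynomial in these solutions has a nonzero value. Comparing dimensions gives the desired inequality up to an additive error.

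The error does not grow when hyperderivatives in $t$ are added to the system, as in Maurischat's prolongations \cite{Mau}. On the other hand, a relation among periods can be differentiated, so a failure of the inequality grows linearly with the number of derivatives. This removes the error. The use of derivations of the ground field in this subject goes back to Denis \cite{D95}.

\subsubsection{Approximate relations}
The comparison needs a Liouville inequality, which an arbitrary point of $\KK^n$ need not satisfy. We therefore carry it out at a very close point that does satisfy one. The resulting inequality shows that a certain analytic system has no more equations than unknowns. Solving the system proves that the two points coincide.

\section{Notation and preliminaries}

\subsection{Power series}

\subsubsection{Definitions}\label{SSS:Series}
Fix a finite set $S=S_1\sqcup\dots\sqcup S_m$ and positive integers $n_j$ prime to $p$, for $j\in S$. We consider points $x=((w_i)_{i\le m},(\beta_j)_{j\in S})$ with $l=m+|S|$ coordinates. The $i$-th \emph{block} consists of $w_i$ and the $\beta_j$ with $j\in S_i$. For $j\in S_i$, define elements of $\FF_p[t][\![x]\!]$ by
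\[
\Omega_i(t,x)=\prod_{k\ge1}\bigl(1-tw_i^{q^k}\bigr),\qquad
\Lambda_j(t,x)=\sum_{k\ge0}\beta_j^{q^k}\,\Omega_i(t,x^{q^k})^{n_j}.
\]
They satisfy
\begin{equation}\label{E:FE}
\Omega_i(t,x)=(1-tw_i^q)\,\Omega_i(t,x^q),\quad
\Lambda_j(t,x)=\beta_j\Omega_i(t,x)^{n_j}+\Lambda_j(t,x^q).
\end{equation}
Let $\psi(t_1,\dots,t_m,x)$ be the vector of these $l$ series, with $t=t_i$ in block $i$. Define $\psi_a$ by
\[
\psi(t_1+\ve,\dots,t_m+\ve,x)=\sum_{a\ge0}\psi_a\ve^a.
\]
A term of $\Omega_i$ of degree $r\ge1$ in $t$ has degree at least $q^r$ in $w_i$. Hence the coefficient in $\psi_a$ of a monomial of degree $k$ in $x$ has degree $O(\log(k+2))$ in $t$, uniformly in $a$. In particular, $\psi$ is entire in $t$ when $|x|<1$.

\subsubsection{Periods}\label{SSS:Periods}
Put
\[
y(x)=\psi(1/w_1,\dots,1/w_m,x)\in\FF_p[\![x]\!]^l.
\]
In one block, write $\theta=1/w_i$, $\eta=\theta\zeta$ and $\alpha_j=\eta^{n_j}\beta_j$. Since $\eta^{q^k-1}=\prod_{s=1}^k(-\theta^{q^s})$, the entries of $y(x)$ in this block are
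\[
\eta/\tpi_\theta\quad\text{and}\quad \Li_{\theta,n_j}(\alpha_j)/\tpi_\theta^{\,n_j}.
\]
Up to constant factors, the nonconstant entries of the usual trivialization of the corresponding motive are $\Omega_i$, the $\Omega_i^{n_j}$ and the $\Lambda_j$.

\subsubsection{Relations}
Let $x$ have coordinates in a complete algebraically closed field $C$, with $|x|<1$ and all $w_i\neq0$. A \emph{type} is a set $\{j\in S_i:n_j=n\}$. A \emph{relation for $x$} is a family $(a_j)$ in $\FF_q[t]$, supported on one type, such that
\begin{equation}\label{E:Rel}
\sum_ja_j\beta_j=(1-tw_i)^nb-b^{(1)}\quad\text{for some } b\in C[t].
\end{equation}

\begin{lemma}\label{L:Rel}
Fix a type, and write $w=w_i$ and $\Omega=\Omega_i$.
\begin{enumerate}
\item[(a)] For given $(a_j)$, condition \eqref{E:Rel} is equivalent to a system of polynomial equations over $\FF_q$ in $x$. The coefficients of $b$ lie in $\FF_q(x)$.
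\item[(b)] If \eqref{E:Rel} holds, then $\sum a_j\Lambda_j=a_0+b(1-tw)^n\Omega^n$ with $a_0\in\FF_q[t]$. Consequently $\sum a_j(1/w)y_j(x)=a_0(1/w)$, and $\deg a_0\le\max\deg a_j$.
\item[(c)] If $\sum a_j\Lambda_j-a_0\in C(t)\Omega^n$ with $a_0,a_j\in\overline{\FF}_q(t)$, and the $a_j$ for $j\in S$ are not all zero, then $x$ has a nonzero relation.
\end{enumerate}
\end{lemma}

\begin{proof}
We must have $\deg b\le\max\deg a_j-n$. Comparing coefficients from the top expresses those of $b$ as polynomials in $w^{\pm1}$ and the $\beta_j$. The remaining coefficients give the equations in (a).

By \eqref{E:FE}, the series $\sum a_j\Lambda_j-b(1-tw)^n\Omega^n$ is fixed by twisting exactly when \eqref{E:Rel} holds. An entire series fixed by twisting lies in $\FF_q[t]$. Evaluating at $1/w$ and using $|y_j(x)|\le1$ gives (b).

The vectors $(a_0,(a_j))$ with $\sum a_j\Lambda_j-a_0\in C(t)\Omega^n$ form a vector space stable under twisting. In (c) we may therefore take their entries in $\FF_q[t]$. Then \eqref{E:Rel} holds with $b\in C(t)$. If $b$ had a pole outside $\overline\FF_q$, it would have a pole $r$ such that $r^q$ is not a pole. But $r^q$ is a pole of $b^{(1)}$, contradicting \eqref{E:Rel}. So an element of $\FF_q[t]$ clears the denominator of $b$.
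\end{proof}

\subsection{Zeros of analytic maps}

\begin{lemma}\label{L:Zero}
Let $h_1,\dots,h_d$ lie in the Tate algebra $T_r$ in $r\ge d$ variables over a complete, algebraically closed, nontrivially valued field. Suppose that every point $W$ of the closed unit polydisk with $|h_i(W)|\le|h_i(0)|$ for all $i$ lies in the open unit polydisk. Then the $h_i$ have a common zero.
\end{lemma}

\begin{proof}
We construct points $W_k$ at which $h_i=0$ for $i\le k$ and $h_i=h_i(0)$ for $i>k$, starting with $W_0=0$. Let $Y$ be an irreducible component, through $W_{k-1}$, of the set defined by $h_i=h_i(W_{k-1})$ for $i\ne k$. It has dimension $e\ge1$. Suppose that $h_k$ has no zero on $Y$, and put $g=1/h_k$ and $\rho=|g(W_{k-1})|$. Then $|g|<\rho$ at all points of $Y$ outside the open polydisk.

Noether normalization \cite[\S6.1.2]{BGR} gives a finite injection $T_e\to\cO(Y)$. Its construction uses only substitutions $X_i\mapsto X_i+X_j^c$, so the coordinates $b_1,\dots,b_e$ of $T_e$ are polynomials over the prime field without constant term. The minimal polynomial $X^s+a_1X^{s-1}+\dots+a_s$ of $g$ has coefficients in $T_e$. By lying over, its roots at a point $b$ are values of $g$ on the fiber over $b$. Thus $|a_i(b)|<\rho^i$ whenever $|b_1|=1$. The Gauss norm is attained at such points, so $\|a_i\|<\rho^i$ for all $i$. This contradicts the equation of $g$ at $W_{k-1}$.
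\end{proof}

\section{Approximate algebraic relations}

\subsection{Presentations}

\subsubsection{Sequences}
Fix a nonprincipal ultrafilter on the integers $\nu\ge2$. Objects may now depend on $\nu$, and assertions about them are meant for almost all $\nu$. An object independent of $\nu$ is called \emph{fixed}. A choice among a fixed finite set of possibilities can always be assumed fixed.

A number in $\mathbb{R}\cup\{\infty\}$ is \emph{moderate} if it is at most $\nu^b$ for some fixed $b$. Otherwise it is \emph{huge}. A polynomial in a fixed number of variables is moderate if its degree is moderate.

We use two uniformity principles. If an assertion holds for every sequence $s_\nu\in\Sigma_\nu$, then for almost all $\nu$ it holds for all elements of $\Sigma_\nu$: choose a counterexample whenever there is one. If a function is moderate on every such sequence, then its supremum on $\Sigma_\nu$ is moderate: choose a value at least $\min(\nu^\nu,\sup-1)$.

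\subsubsection{Definitions}
Let $(L,v)$ be an algebraically closed valued field with a trivially valued subfield $\kappa$. In this section polynomials have coefficients in $\kappa$, and points have a fixed number of coordinates, all with $v\ge0$. The valuation of a vector is the least valuation of its entries.

An element is \emph{negligible} if its valuation is huge. We write $\omega\approx\omega'$ if $\omega-\omega'$ is negligible. A point $\omega$ is \emph{free} if no nonzero moderate polynomial is negligible at $\omega$. It is \emph{tame} if every moderate polynomial negligible at $\omega$ vanishes at $\omega$.

A \emph{presentation} of $\omega$ consists of a free subfamily $\omega_I$ and, for each $k\notin I$, a nonzero moderate polynomial $R_k(W_I,W_k)$ negligible at $\omega$. It is \emph{exact} if every $R_k(\omega)=0$. A presentation of $\omega$ is also one of every $\omega'\approx\omega$.

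\begin{lemma}\label{L:Pres}
\begin{enumerate}
\item[(a)] Every free subfamily of $\omega$ extends to a presentation. Given a presentation, one can make it exact by changing negligibly those $\omega_k$ with $R_k(\omega)\ne0$.
\item[(b)] Suppose that $\omega$ has an exact presentation. There is a moderate $\mu$ such that, for all $D\ge1$, the values at $\omega$ of the polynomials of degree at most $D$ span a $\kappa$-space of dimension at most $\mu D^{|I|}$.
\item[(c)] In this case, the values at $\omega$ of any $|I|+1$ moderate polynomials satisfy a nonzero moderate equation, and $\omega$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take a maximal free subfamily. By freeness, $R_k$ involves $W_k$ and its leading coefficient is not negligible at $\omega_I$. Factor $R_k(\omega_I,W_k)$ into a moderate number of linear factors. One of them is negligible at $\omega_k$.

For (b), let $a\in\kappa[\omega_I]$ be the product of the leading coefficients. Each $a\omega_k$ satisfies a monic equation of degree $\delta_k=\deg_{W_k}R_k$ whose coefficients are moderate polynomials in $\omega_I$. If $\deg P\le D$, then $a^DP(\omega)$ is thus a combination of the monomials $\prod(a\omega_k)^{e_k}$ with $e_k<\delta_k$. The coefficients have degree at most $\mu'D$ in $\omega_I$, for a moderate $\mu'$. This gives the bound.

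For (c), the monomials of degree at most $D$ in each of the given values number more than $D^{|I|+1}$. By (b) they are linearly dependent for some moderate $D$. Apply this to $\omega_I$ and a nonzero value $P(\omega)$, and divide the equation by a power of $P(\omega)$. We find that $P(\omega)$ divides, in the valuation ring, a nonzero moderate polynomial in $\omega_I$. So $P(\omega)$ is not negligible.
\end{proof}

\subsection{A multiplicity estimate}

The next lemma plays the role of the multiplicity estimates of Nesterenko and Nishioka in Mahler's method \cite{Ni}.

\begin{lemma}\label{L:Mult}
Let $L$ have characteristic $p$, and let $q_1>1$ be a fixed power of $p$. Let $\varsigma$ be an isometric automorphism of $L$ with $\varsigma(\kappa)=\kappa$. Suppose that $\omega=\varsigma(\omega)$ has an exact presentation with free part $\omega_I$. Put
\[
\Theta(Y)=H\bigl(\omega,\varsigma(Y)^{q_1}\bigr),
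\]
where $H$ is a vector of moderate polynomials. If $\Theta(g)=g$ and the coordinates of $(\omega_I,g)$ are algebraically independent over $\kappa$, then $(\omega_I,g)$ is free.
\end{lemma}

\begin{proof}
Extend the presentation of $\omega$ to a presentation $(R_k)$ of $(\omega,g)$. By Lemma~\ref{L:Pres}(a), for some finite huge $U$ the set
\[
\Sigma=\{Y: v(Y-g)\ge U,\ R_k(\omega,Y)=0\text{ for all }k\}
\]
is nonempty. For $Y\in\Sigma$ the point $(\omega,Y)$ is tame. Hence so are $(\omega,\varsigma(Y))$ and $(\omega,\Theta(Y))$. Moreover,
\[
v(\Theta(Y)-g)\ge q_1\,v(Y-g).
\]
So the $R_k$ are negligible at $(\omega,\Theta(Y))$, and therefore vanish there.

By uniformity, $\Theta(\Sigma)\subseteq\Sigma$ for almost all $\nu$. For each such $\nu$ the iterates of a point of $\Sigma$ converge to $g$. Thus $R_k(\omega,g)=0$ for all $k$. By algebraic independence, every coordinate of $g$ belongs to the free part.
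\end{proof}

\subsection{Smooth presentations}

\subsubsection{The field $F$}\label{SSS:F}
Let $\FF$ be the field with $q_1=q^{e_0}$ elements. Let $\cO=\FF[\![z_1,\dots,z_f]\!]$ with $f\ge1$, and let $v$ be the order of vanishing at the origin. Let $F$ be the completion of the fraction field of $\cO$, and $\CC$ the completed algebraic closure of $F$. The field $\FF$ is algebraically closed in $F$. The hyperderivatives $\partial^{(a)}$ in $z$ extend to $F$ and satisfy $v(\partial^{(a)}g)\ge v(g)-|a|$.

Take $\kappa=\FF$ and $L=\CC$. A presentation of a fixed point $\omega$ with coordinates in $\cO$ is \emph{smooth} if no $\partial R_k/\partial W_k$ is negligible at $\omega$. Hensel's lemma then gives a unique $\omega'\approx\omega$ with $\omega'_I=\omega_I$ for which it is exact. The coordinates of $\omega'$ lie in $F$.

\begin{lemma}\label{L:Smooth}
Suppose that $f$ coordinates $\omega_{I_0}$ of $\omega$ have nonzero Jacobian determinant with respect to $z$. Then $\omega$ has a smooth presentation with $I\supseteq I_0$.
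\end{lemma}

\begin{proof}
Take $\omega^1\approx\omega$ as in Lemma~\ref{L:Pres}(a). Its free part is fixed, hence algebraically independent, and so is a transcendence basis of $\FF(\omega^1)$. Since $\FF$ is perfect, some subfamily $\omega^1_I$ is a separating transcendence basis. Any such subfamily is free, by tameness. The irreducible equations of the other coordinates over it are moderate by Lemma~\ref{L:Pres}(c). Their derivatives are nonzero at $\omega^1$, hence not negligible. We obtain a smooth presentation of $\omega$.

Let $\omega^2$ be the resulting point over $F$. The Jacobian of $\omega^2_{I_0}$ is nonzero by continuity. Thus $\omega^2_{I_0}$ extends to a separating transcendence basis of $\FF(\omega^2)$ consisting of coordinates. Repeat the argument with this basis.
\end{proof}

\section{Algebraic independence of hyperderivatives}\label{S:Jets}

\subsection{The difference field}

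Nothing in this section depends on $\nu$.

\subsubsection{Notation}\label{SSS:L}
Let $\fc$ be an algebraically closed extension of $\FF$, with the trivial valuation. Let $L_0$ be the completion of $\fc(Z_1,\dots,Z_f)$ for the order at the origin. The substitution $z\mapsto Z$ embeds $F$ in $L_0$, and in this section we identify $F$ with its image.

Let $\tau$ be the continuous $\fc$-linear endomorphism $Z\mapsto Z^{q_1}$ of $L_0$. It acts on $F$ as the $q_1$-th power map. By considering initial forms one sees that its fixed field is $\fc$. In the same way, for each subfield $\fc_0\subseteq\fc$, the field $\fc$ and the closure of $\fc_0(Z)$ are linearly disjoint over $\fc_0$.

\begin{proposition}\label{P:Jets}
Let $K\subseteq F$ be finitely generated over $\FF$. Let $x\in K^l$ have $v(x)>0$ and all $w_i\ne0$, and let $\xi_1,\dots,\xi_m\in\fc\setminus\overline\FF_q$. Assume:
\begin{enumerate}
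\item[(i)] $x$ has no nonzero relation;
\item[(ii)] if $i\ne i'$ and $w_i$, $w_{i'}$ are algebraically dependent, then one of them has separable degree at least $m$ over the field generated over $\FF$ by the other.
\end{enumerate}
Then for every $J$, the $lJ$ entries of $\psi_0(\xi,x),\dots,\psi_{J-1}(\xi,x)$ are algebraically independent over $\cK:=\fc K$.
\end{proposition}

For $m=1$ and $S=\emptyset$, compare \cite{Mau}. In the proof we work modulo $\ve^J$, and write $\Omega_i(\ve)$ and $\Lambda_j(\ve)$ for the values at $t=\xi_i+\ve$.

Choose a normal affine variety $\mathcal X$ over $\FF$ with function field $K$, on which the $w_i$ are regular. Then $\cK$ is the function field of $\mathcal X_\fc$. The map $\tau$ comes from the Frobenius morphism of $\mathcal X$, so it permutes the prime divisors of $\mathcal X_\fc$.

\subsection{The series $\Omega_i$}

\begin{lemma}\label{L:Div}
Every nonempty $E\subseteq\{1,\dots,m\}$ contains an index $i$ with the following property. There is a prime divisor $D$ of $\mathcal X_\fc$ on which $w_i=1/\xi_i$, and on which no $w_{i'}$ with $i'\in E\setminus\{i\}$ is identically equal to $\xi_{i'}^{-q^k}$ for any $k\in\mathbb Z$.
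\end{lemma}

\begin{proof}
Let $K_0$ be the algebraic closure in $K$ of one of the fields $\FF(w_i)$, $i\in E$. Among the $i\in E$ with $w_i\in K_0$, choose one for which the separable degree of $K_0/\FF(w_i)$ is largest. By (ii), every other $w_{i'}\in K_0$ with $i'\in E$ has separable degree at least $m$ over $\FF(w_i)$.

Each $\FF$-embedding $\iota:K_0\to\fc$ with $\iota(w_i)=1/\xi_i$ gives a prime divisor, through a minimal prime of $K\otimes_{K_0,\iota}\fc$. On this divisor the elements of $K\setminus K_0$ are nonconstant, and $w_{i'}\in K_0$ has the value $\iota(w_{i'})$. As $\iota$ varies, this value runs equally often through at least $m$ conjugates over $\FF(\xi_i)$.

At most one of these conjugates has the form $\xi_{i'}^{-q^k}$. Indeed, if an automorphism over $\FF(\xi_i)$ sent a conjugate $r$ to $r^{q^k}$ with $k\neq0$, iterating it would show that $r\in\overline\FF_q$. The proportion of unsuitable $\iota$ is therefore at most $(m-1)/m$.
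\end{proof}

\begin{lemma}\label{L:Omega}
The $mJ$ coefficients of the $\Omega_i(\ve)$ are algebraically independent over $\cK$.
\end{lemma}

\begin{proof}
Put $A_{i,s}(\ve)=\prod_{k=1}^{se_0}(1-(\xi_i+\ve)w_i^{q^k})$, so that $\tau^s\Omega_i(\ve)=\Omega_i(\ve)/A_{i,s}(\ve)$. Take variables $Y_{i,a}$, put $Y_i(\ve)=\sum_aY_{i,a}\ve^a$, and extend $\tau$ to $\cK[Y]$ by the same formula. This action preserves leading monomials for a lexicographic order with $Y_{i,a+1}>Y_{i,a}$. So a nonzero algebraic relation $P$ with least leading monomial satisfies $\tau P\in\cK P$. It suffices to prove that every nonzero $P$ with $\tau P\in\cK P$ is a multiple of a monomial in the $Y_{i,0}$.

Let $E$ be the set of blocks occurring in $P$, and take $i$ and $D$ from Lemma~\ref{L:Div}. Define prime divisors $D_k$, $k\in\mathbb Z$, by $D_0=D$ and the rule that $g$ vanishes on $D_k$ if and only if $\tau g$ vanishes on $D_{k+1}$. They are distinct, since $w_i$ takes distinct values on them. Hence each element of $\cK^\times$ is a unit along $D_k$ for $|k|$ large.

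Take $k$ large and $s=2k$, and let $o$ be the Gauss valuation along $D_k$. Let $P^{\tau^s}$ result from applying $\tau^s$ to the coefficients of $P$. For some $\lambda\in\cK^\times$,
\begin{equation}\label{E:Eigen}
P^{\tau^s}(Y)=\lambda P\bigl((A_{i',s}Y_{i'})_{i'\in E}\bigr).
\end{equation}
The nonzero coefficients of $P$ and of $P^{\tau^s}$ are units along $D_k$. All the factors of the $A_{i',s}$ are invertible along $D_k$, with one exception in block $i$. That factor is $\varpi(1+r\ve)$, where $\varpi=1-\xi_iw_i^{q_1^k}$ and $o(r)=-o(\varpi)<0$.

Each nonzero component $P_\delta$ of degree $\delta$ in block $i$ satisfies \eqref{E:Eigen}. Its leading coefficient gives $o(\lambda)+\delta o(\varpi)=0$. So $P=P_\delta$ for a single $\delta$. Invertible substitutions preserve $o$. It follows that the result of substituting $(1+r\ve)Y_i$ for $Y_i$ in $P$ is integral along $D_k$.

With an indeterminate in place of $r$, this substitution gives a polynomial independent of $k$. We may assume that its nonzero coefficients are units along $D_k$. Since $o(r)<0$, it cannot involve the indeterminate. The elements $1+c\ve$ generate $1+\ve\,\overline{\cK}[\ve]$ modulo $\ve^J$. Hence $P=Y_{i,0}^\delta P_1$, where $P_1$ does not involve block $i$. We conclude by induction on $|E|$.
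\end{proof}

\subsection{The series $\Lambda_j$}

\begin{proof}[Proof of Proposition~\ref{P:Jets}]
The first step is the usual argument for additive difference equations; compare \cite[Ch.~3]{Ni} and \cite{E}. Let $\cK_1$ be generated over $\cK$ by the coefficients of the $\Omega_i(\ve)$. Let $\Lambda$ be the vector of coefficients of the $\Lambda_j(\ve)$. By \eqref{E:FE},
\[
(1-\tau)\Lambda_j(\ve)=B_j(\ve)\,\Omega_i(\ve)^{n_j},\qquad B_j(\ve)\in\cK[\ve],\quad j\in S_i.
\]
Suppose that $\Lambda$ satisfies a nonzero equation $P$ over $\cK_1$. Take $P$ monic with least leading monomial. It is fixed by $\tau$, acting on the variables by the translations above. So $P(\Lambda+Y)\in\fc[Y]$.

The polynomials $P_0\in\fc[Y]$ with $P_0(Y-\Lambda)\in\cK_1[Y]$ are stable under hyperderivatives. A nonconstant one of least degree has only constant hyperderivatives of positive order. It is therefore additive up to a constant. Thus the $\fc$-space
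\[
\mathcal A=\{G\in\fc[Y]\text{ additive}: G(\Lambda)\in\cK_1\}
\]
is nonzero. Membership in $\mathcal A$ is equivalent to $G((1-\tau)\Lambda)\in(1-\tau)\cK_1$.

By Lemma~\ref{L:Omega}, the group $\mathcal G=((\fc[\ve]/\ve^J)^\times)^m$ acts on $\cK_1$ by $\Omega_i(\ve)\mapsto\gamma_i\Omega_i(\ve)$. The action commutes with $\tau$ and has fixed field $\cK$. So $\mathcal A$ is stable under $Y_j(\ve)\mapsto\gamma_i^{n_j}Y_j(\ve)$.

The characters $\gamma_i^{np^e}$ of $(\fc^\times)^m$, with $p\nmid n$, are distinct. Hence $\mathcal A$ contains $G^{p^e}$ for some nonzero linear form $G$ supported on one type, say with data $(i,n)$. For this type and this $e$, such forms make up a vector space. It is stable under $Y(\ve)\mapsto(1+\ve)Y(\ve)$, because $1+\ve$ is an $n$-th power. It is therefore stable under $Y(\ve)\mapsto\ve Y(\ve)$. Applying this repeatedly, we obtain $a_j\in\fc$, not all zero, such that $h=\sum a_j\Lambda_j(0)$ lies in the perfect closure of $\cK_1$.

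For $\gamma\in\mathcal G$, the element $\gamma h-\gamma_i(0)^nh$ is fixed by $\tau$ and so lies in $\fc$. Choose one $\gamma$ with $\gamma_i(0)^n\ne1$. After subtracting a constant $a_0$ from $h$, this element vanishes for the chosen $\gamma$. Since $\mathcal G$ is commutative, it then vanishes for all $\gamma$. Thus for some $e$,
\[
\sum a_j^{p^e}\Lambda_j(0)^{p^e}-a_0^{p^e}\in\cK\cdot\Omega_i(0)^{np^e}.
\]

By \S\ref{SSS:L}, the field $\cK$ and the closure of $\FF(\xi_i)(Z)$ are linearly disjoint over $K(\xi_i)$. Expand the constants in a basis of $\fc$ over $\FF(\xi_i)$, and identify $\xi_i$ with $t$. We obtain
\[
\sum c_j\Lambda_j(t,x)^{p^e}-c_0\in K(t)\,\Omega_i(t,x)^{np^e},
\]
with $c_0,c_j\in\FF(t)$ and some $c_j\neq0$, $j\in S$. Separate the powers of $t$ modulo $p^e$ and take $p^e$-th roots. Lemma~\ref{L:Rel}(c) now contradicts (i).
\end{proof}

\section{Galois groups and transcendence}

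\subsection{Reduction to power series}

\begin{theorem}\label{T:Tech}
Let $x\in\KK^l$ satisfy $|x|<1$. Suppose that $w_1,\dots,w_m$ are nonzero and pairwise algebraically independent over $\FF_q$, and that $x$ has no nonzero relation. Then $\trdeg\FF_q(x,y(x))\ge l+1$.
\end{theorem}

\subsubsection{A generic solution}
Let $\fp\subseteq\FF_q[X,Y]$ be the ideal of $(x,y(x))$. Let $\mathfrak a\subseteq\FF_q[\![X]\!]$ be generated by the series $P(X,y(X))$, $P\in\fp$. Choose a minimal prime $\fq$ of $\mathfrak a$ whose elements vanish at $x$, and put $A=\FF_q[\![X]\!]/\fq$. The kernel of $\FF_q[X,Y]\to A$ is $\fp$. Since $w_1\ne0$, the dimension $f$ of $A$ is positive.

The complete local domain $A$ is excellent. So the normalized blow-up of its maximal ideal is regular at some closed point of the exceptional divisor. Completing there gives a local embedding of $A$ in a ring $\cO=\FF[\![z_1,\dots,z_f]\!]$ as in \S\ref{SSS:F}, with the $z_k$ in the fraction field of $A$.

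\emph{From now on $x$ denotes the image of $X$ in $\cO^l$.} The ideal $\fp$ is unchanged. By Lemma~\ref{L:Rel}(a), so are the hypotheses and the conclusion of Theorem~\ref{T:Tech}.

\subsubsection{Isolation}
The module of differentials of the fraction field of $A$ has dimension $f$. It is generated by the $dX_k$, subject to the relations $d\fq$. As it contains the $dz_k$, some $f$ coordinates $x_{I_0}$ have nonzero Jacobian in $z$, and their differentials form a basis. Hence there are $l-f$ elements of $\fq$ whose Jacobian in the remaining variables is nonzero at $x$.

Since $\fq$ is minimal over $\mathfrak a$, a power of each of these elements, multiplied by a series not vanishing at $x$, lies in $\mathfrak a$. If $(X,Y)$ is an integral zero of $\fp$ with $v(X)>0$, then all elements of $\mathfrak a$ have valuation at least $v(Y-y(X))$ at $X$. Taylor's formula therefore gives a constant $c>0$ such that
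\begin{equation}\label{E:Loj}
v\bigl((X,Y)-(x,y(x))\bigr)\ \ge\ c^{-1}v\bigl(Y-y(X)\bigr)-c
\end{equation}
for all zeros $(X,Y)$ of $\fp$ over $\CC$ that are sufficiently close to $(x,y(x))$ and have $X_{I_0}=x_{I_0}$.

\subsubsection{Removing inseparability}
Write $w_i=u_i^{p^{e_i}}$, where $u_i\in\cO$ is not a $p$-th power, and put $\xi_i=1/u_i$. Fix $e$ with $q^e\ge p^{e_i}$ for all $i$. Let $\tx$ be obtained from $x$ by raising block $i$ to the power $q^e/p^{e_i}$. Put
\[
\ty=\psi(\xi,\tx),\qquad \omega=(x,\,y(x),\,u,\,\ty).
\]
The coordinates of $\omega$ lie in $\cO$. In block $i$, the $p^{e_i}$-th power of $\ty$ is $\psi(1/w,x^{q^e})$. By \eqref{E:FE}, each coordinate of $u$ and $\ty$ is thus a $p$-power root of a rational function regular at $(x,y(x))$.

\subsubsection{The approximating point}
Choose a smooth presentation $(I,(R_k))$ of $\omega$ with $I\supseteq I_0$, by Lemma~\ref{L:Smooth}. Let $\omega'=(x',y',u',\ty')$ be the corresponding tame point over $F$. Define $\tx'$ and $\xi'$ from $x'$ and $u'$ as above. Let $S'\subseteq S$ be maximal such that $x'$ has no nonzero relation supported in $S'$. Put
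\[
d=m+|S'|,\qquad r=|I|-f.
\]
The family $\omega_I$ is fixed and free, hence algebraically independent. Therefore
\begin{equation}\label{E:r}
r+1\le|I|\le\trdeg\FF_q(x,y(x)).
\end{equation}
We shall prove that $d\le r$, and then that $S'=S$.

\subsection{Comparison of dimensions}

\begin{proposition}\label{P:Count}
We have $d\le r$.
\end{proposition}

\begin{proof}
In this proof we omit from $\psi$ the entries indexed by $S\setminus S'$. Fix $b_0$ with $\deg R_k\le\nu^{b_0}$ for all $k$. Fix positive integers $b$ and $J$, and put $N=\nu^b$. Constants written $c_J$ are fixed but may depend on $J$. Let $\Psi_J=(\psi_0,\dots,\psi_{J-1})$, a vector with $dJ$ entries.

\smallskip
\emph{Step 1: freeness.}
We check the hypotheses of Proposition~\ref{P:Jets} for $\tx'$ and the index set $S'$. Condition (i) is unaffected by applying a power of Frobenius to a block.

Suppose that (ii) fails for a pair $\tilde w'_i,\tilde w'_{i'}$. Their irreducible equation has the form $G(W_1^{p^a},W_2^{p^{a'}})$, where $\min(a,a')=0$ and $G$ has degree less than $m$ in each variable. Two of its terms have the same valuation. Since $v(\tilde w'_i)$ and $v(\tilde w'_{i'})$ are fixed and positive, this bounds $a$ and $a'$. So the equation may be assumed fixed. It then holds for $\tilde w_i,\tilde w_{i'}$, contrary to their independence.

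Let $\fc$ be an algebraic closure of $F$, with the trivial valuation, and regard $\xi'$ as a point of $\fc^m$. Write $g\mapsto g^*$ for the embedding $F\to L_0$ of \S\ref{SSS:L}. By Proposition~\ref{P:Jets}, the entries of $\Psi_J(\xi',\tx'^*)$ are algebraically independent over $\fc(\omega'^*)$.

Expanding coefficients in an $\FF$-basis of $\fc$ shows that $\omega_I^*$ is free over $\fc$. So $\omega'^*$ has an exact presentation over $\fc$. Let $\varsigma$ be an isometric automorphism of $\overline{L_0}$ that fixes $Z$ and takes $q_1$-th roots in $\fc$. It fixes $\omega'^*$, and $\tau(g)=\varsigma(g)^{q_1}$ on $L_0$. By \eqref{E:FE} and Lemma~\ref{L:Mult}, the point $\Psi_J(\xi',\tx'^*)$ is free. Hence so is $\Psi_J(\xi',\tx^*)\approx\Psi_J(\xi',\tx'^*)$.

\smallskip
\emph{Step 2: nonvanishing of a twist.}
Put $T=N\nu$. By tameness, the nonzero values at $u'$ of the polynomials over $\FF$ of degree at most $mT$ have valuation at most some moderate $V$. Let $s$ be least such that $q_1^s>V+T$. Then $q_1^s$ is moderate, and $s$ \emph{does not depend on $J$}.

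Let $P\ne0$ be a polynomial over $\FF$ in $dJ$ variables, of degree at most $N$. We claim that
\begin{equation}\label{E:Value}
P\bigl(\Psi_J(\xi,\tx^{q_1^s})\bigr)\ \text{is not negligible.}
\end{equation}
Write $P(\Psi_J(t,\tx^*))=\sum_gP_g(t)Z^g$, with $P_g\in\FF[t_1,\dots,t_m]$. By \S\ref{SSS:Series}, $\deg P_g=O(N\log(|g|+2))$. By Step 1, the least $|g|$ with $P_g(\xi')\ne0$ is a moderate number $k$. In particular, $\deg P_g\le T$ for $|g|\le k$. After multiplication by $(u_1\cdots u_m)^T$, the value in \eqref{E:Value} becomes
\[
\sum_g p_g\,z^{q_1^sg},\qquad p_g=(u_1\cdots u_m)^TP_g(\xi).
\]

The terms with $|g|<k$ are negligible. For $|g|=k$ the $p_g$ lie in $\cO$, and their least order $V_0$ is at most $V$. Since $V_0<q_1^s$, initial forms of degree $V_0$ belonging to different $g$ contribute different monomials. So these terms sum to an element of order exactly $kq_1^s+V_0$.

For $|g|=k+j$ with $j\ge1$, the degree bound gives $v(p_g)\ge-jT$. These terms have valuation greater than $kq_1^s+V$. This proves \eqref{E:Value}.

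\smallskip
\emph{Step 3: differentiation.}
Each $u_i$ has a nonzero differential. So we can choose $\gamma_k\in\FF[x_{I_0}]$, for $k\in I_0$, such that the derivation $\sum\gamma_k\,\partial/\partial x_k$ kills no $u_i$. Since the Jacobian of $x_{I_0}$ is nonzero, we can solve recursively for a vector $\delta$ with entries in $\ve F[\ve]/\ve^J$ such that the continuous homomorphism
\[
\cT:F\to F[\ve]/\ve^J,\qquad \cT g=\sum_a\partial^{(a)}g\cdot\delta^a,
\]
satisfies $\cT x_k=x_k+\gamma_k\ve$ for $k\in I_0$.

Fix $s_0$ with $q^{s_0}\ge J$. Then $\cT$ fixes $\tx^{q^{s_0}}$, so in block $i$
\[
\cT\psi(\xi,\tx^{q^{s_0}})=\sum_{a<J}\psi_a(\xi,\tx^{q^{s_0}})\,(\cT\xi_i-\xi_i)^a.
\]
The coefficient of $\ve$ in $\cT\xi_i$ is nonzero, and the entries of $\psi(\xi,\tx^{q^{s_0}})$ lie in $\FF(\omega)$. Using \eqref{E:FE} once more, we see that the entries of $\Psi_J(\xi,\tx)$ are fixed rational functions of the coefficients of $\cT\omega$.

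Iterating \eqref{E:FE} expresses the entries of $\Psi_J(\xi,\tx^{q_1^s})$ as polynomials of bounded degree in those of $\Psi_J(\xi,\tx)$. The coefficients are rational functions of $(u,x)$, with numerators and a common denominator of degree at most $c_Jq_1^s$. This denominator is a product of powers of the $u_i$ and units of $\cO$.

Now replace $\omega$ by $\omega'$ in all these expressions. Since $\cT\omega'\approx\cT\omega$, this changes the value in \eqref{E:Value} negligibly. Call the new value $\ell(P)$. The map $\ell$ is $\FF$-linear, and it is injective by \eqref{E:Value} and uniformity.

\smallskip
\emph{Step 4: the count.}
Let $\rho$ be the family of the $r(J-1)$ coefficients of $\ve,\dots,\ve^{J-1}$ in the $\cT\omega_k$, $k\in I\setminus I_0$. For $k\notin I$, expand the equation $R_k(\cT\omega_I,\cT\omega'_k)=0$. By induction on $a$, the coefficient of $\ve^a$ in $\cT\omega'_k$ is a polynomial of degree at most $c_J\nu^{b_0}$ in $(\omega',\rho)$, divided by a fixed power of $(\partial R_k/\partial W_k)(\omega')$.

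So, after multiplication by a denominator independent of $P$, each $\ell(P)$ is a polynomial of degree at most $c_JNq_1^s\nu^{b_0}$ in $\omega'$ and at most $c_JN\nu^{b_0}$ in $\rho$. Lemma~\ref{L:Pres}(b) and the injectivity of $\ell$ give
\[
N^{dJ}\le c_J\,\mu\,(Nq_1^s\nu^{b_0})^{|I|}\,(N\nu^{b_0})^{rJ}.
\]
Here $\mu(Nq_1^s\nu^{b_0})^{|I|}\le\nu^{b_1}$, with $b_1$ independent of $J$. Comparing exponents of $\nu$, we obtain
\[
bdJ\le b_1+(b+b_0)rJ.
\]
Let $J\to\infty$, and then $b\to\infty$.
\end{proof}

\subsection{Relations of moderate degree}

The next proof follows the method of Y.-T.~Chen \cite{Chen}, which reduces relations among points of a Drinfeld module to linear equations over $\FF_q[t]$.

\begin{lemma}\label{L:Small}
For each $j_0\in S\setminus S'$, the point $x'$ has a relation $(a_j)$ of moderate degree, supported in $S'\cup\{j_0\}$, with $a_{j_0}\ne0$.
\end{lemma}

\begin{proof}
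Such a relation exists by the maximality of $S'$, so only its degree is in question. By Lemma~\ref{L:Rel}(a), any $b$ in \eqref{E:Rel} has coefficients in $K=\FF(\omega')$. For every absolute value on $\overline K$, taking Gauss norms in \eqref{E:Rel} gives
\[
\|b\|\le\max(1,|x'|)^n.
\]
Let $\mathcal B$ be the $\FF_q$-space of elements of $K$ satisfying all these bounds.

Let $a$ be the product of leading coefficients used in Lemma~\ref{L:Pres}(b). The field $K$ is separable of moderate degree over $\FF(\omega_I)$. It has a basis $(\epsilon_k)$ consisting of moderate monomials in the $a\omega'_i$. For $g\in\mathcal B$, the elements $a^ng\epsilon_k$ are integral over $\FF[\omega_I]$. Applying the bounds to the extensions of the total degree valuation shows that their traces are polynomials of moderate degree. These traces determine $g$. Hence $\dim\mathcal B$ is moderate.

For $b\in\FF_q[t]\otimes_{\FF_q}\mathcal B$, equation \eqref{E:Rel} is a linear system over $\FF_q[t]$ in the $a_j$ and the coordinates of $b$. It has a moderate number of unknowns, and its coefficients have degree at most $n$. By Cramer's rule, its solution space over $\FF_q(t)$ is spanned by polynomial solutions of moderate degree. One of these has $a_{j_0}\ne0$.
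\end{proof}

\subsection{Dimensions and transcendence degrees}\label{SS:End}

\begin{proof}[Proof of Theorem~\ref{T:Tech}]
We show that $\omega'=\omega$. Then $S'=S$ and $d=l$, and the theorem follows from Proposition~\ref{P:Count} and \eqref{E:r}.

Suppose instead that the huge number $U_1=v(\omega'-\omega)$ is finite, and put $U=\lfloor\sqrt{U_1}\rfloor$. Let $\BB$ be the polydisk $v(W-\omega_I)\ge U$ over $\CC$. Hensel's lemma in the Tate algebra of $\BB$ solves the equations $R_k=0$ by an analytic map $\varphi$, with
\[
\varphi(W)_I=W,\qquad \varphi(\omega_I)=\omega',\qquad \varphi(W)\approx\omega.
\]
Every $\varphi(W)$ has an exact presentation and so is tame. In particular, it satisfies all fixed polynomial equations of $\omega$.

The polynomials over $\FF$ that vanish identically on $\varphi$ form a prime ideal of dimension $|I|$. It is contained in the ideal of $\omega'$, which has the same dimension, so the two are equal. Write $(X,Y)$ for the first two groups of coordinates of $\varphi(W)$. By Lemma~\ref{L:Rel}(a), the relations of Lemma~\ref{L:Small} are relations for $X$.

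Take one of them, and let $w$ be the first coordinate of its block in $X$. Lemma~\ref{L:Rel}(b) gives $\sum a_j(1/w)y_j(X)=a_0(1/w)$ with $a_0$ moderate. Since $Y\approx y(X)$, tameness shows that the same equation holds with $Y$ in place of $y(X)$. Hence
\[
\sum_ja_j(1/w)\bigl(Y_j-y_j(X)\bigr)=0.
\]
Let $h(W)$ be the vector of the $d$ entries of $Y-y(X)$ belonging to the $\Omega_i$ and to $S'$. It is analytic on $\BB$. We have shown that $v(Y-y(X))\ge v(h(W))-\mu_1$ for a moderate $\mu_1$.

Restrict to the slice $W_{I_0}=x_{I_0}$, a polydisk of dimension $r$. On it \eqref{E:Loj} applies. The remaining coordinates of $\varphi(W)$ are $p$-power roots of fixed rational functions of $(X,Y)$. So there are a fixed $c_1>0$ and a moderate $\mu_2$ such that, on the whole slice,
\[
v(\varphi(W)-\omega)\ge c_1^{-1}v(h(W))-\mu_2.
\]
At the center, $v(h(\omega_I))\ge U_1$. Also $c_1^{-1}U_1-\mu_2>U$. Since $d\le r$, Lemma~\ref{L:Zero} gives a point $W$ of the slice with $h(W)=0$. The last displayed inequality forces $\varphi(W)=\omega$. Then $W=\omega_I$, and so $\omega'=\omega$, a contradiction.
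\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Associate to $M_1,\dots,M_m$ a point $x$ as in \S\ref{SSS:Periods}. Let $S'\subseteq S$ be maximal with no nonzero relation for $x$ supported in it. By Lemma~\ref{L:Rel}(b), each $\Lambda_j$ with $j\in S_i$ lies in the field generated over $\KK(t)$ by $\Omega_i$ and the $\Lambda_{j'}$ with $j'\in S'\cap S_i$. Thus
\[
\dim\Gamma_{M_i}\le1+|S'\cap S_i|.
\]
The coordinates of $x$ and $y(x)$ are algebraic over $L_{M_1}\cdots L_{M_m}$. Apply Theorem~\ref{T:Tech} with $S'$ in place of $S$.
\end{proof}

\section{Application to Carlitz logarithms}\label{S:App}

\subsection{Polylogarithms}

\begin{theorem}\label{T:Poly}
Let $\theta_1,\dots,\theta_m$ be as in Theorem~\ref{T:Main}. For $j\in S_i$, let $\alpha_j\in\KK$ satisfy $|\alpha_j|<|\theta_i|^{n_jq/(q-1)}$. Suppose that for each $i$ and $n$, the numbers $\tpi_{\theta_i}^{\,n}$ and $\Li_{\theta_i,n}(\alpha_j)$, for $j\in S_i$ with $n_j=n$, are linearly independent over $\FF_q(\theta_i)$. Then
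\[
\trdeg\FF_q\bigl(\theta_i,\ \tpi_{\theta_i},\ \alpha_j,\ \Li_{\theta_i,n_j}(\alpha_j): i\le m,\ j\in S_i\bigr)\ge1+m+|S|.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{L:Rel}(b) and \S\ref{SSS:Periods}, a nonzero relation for the associated point $x$ would contradict the linear independence. So Theorem~\ref{T:Tech} applies.
\end{proof}

\subsection{Logarithms and exponentials}

\begin{proof}[Proof of Theorem~\ref{T:Schanuel}]
Let $V_i$ be the $\FF_q(\theta_i)$-span of the $\lambda_{ij}$, and put $V_i^+=V_i+\FF_q(\theta_i)\tpi_{\theta_i}$. We have $\exp_\theta(\theta z)=\theta\exp_\theta(z)+\exp_\theta(z)^q$. Hence the algebraic closure of the field generated by $\theta_i$, a basis of such a space, and the exponentials of that basis does not depend on the basis.

Choose a basis of $V_i^+$ consisting of $\tpi_{\theta_i}$ and elements $\lambda$ so small that $\lambda=\Li_{\theta_i,1}(\exp_{\theta_i}\lambda)$. By Theorem~\ref{T:Poly}, the field attached to $V_1^+,\dots,V_m^+$ has transcendence degree at least $1+\sum\dim V_i^+$. Since $\exp_{\theta_i}(\tpi_{\theta_i})=0$, passing from $V_i^+$ to $V_i$ lowers the transcendence degree by at most $\dim V_i^+-\dim V_i$.
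\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Tower}]
The element $\theta_1$ is transcendental because $|\theta_1|>1$. Suppose that $\theta_1,\dots,\theta_m$ are algebraically independent. By Theorem~\ref{T:Schanuel}, the numbers $\theta_i$, $\lambda_i$ and $\exp_{\theta_i}(\lambda_i)$ with $i\le m$ generate a field of transcendence degree at least $m+1$. They are all algebraic over $\FF_q(\theta_1,\dots,\theta_{m+1})$. The corollary follows by induction.
\end{proof}

\end{document}
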